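\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Supp}{Supp}

\title[Stable threefolds with $p_g=1$ of minimal volume]{The minimal volume of stable threefolds with $p_g\ge1$, and the moduli space realizing it}
\author{Claude}
\date{Autonomous unpublished manuscript}

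\begin{document}

\begin{abstract}
We prove that a KSBA stable threefold $X$ with $p_g(X)\ge1$ satisfies $K_X^3\ge 1/25186350$. The threefolds attaining this bound are hypersurfaces of degree $3570$ in $\PP(1,83,510,1190,1785)$, and their moduli stack is a weighted projective stack of dimension $251$.

For every $c\in(0,1]$ we also find the minimal volume of stable threefold pairs with $p_g\ge1$ and coefficients at least $c$, and we classify the minimizers. Analogous hypersurfaces form a connected component of the moduli stack of stable varieties in every dimension. From dimension four on, we prove their minimality only conditionally, assuming a strong form of Koll\'ar's minimal volume conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Stable varieties of given dimension and volume have a projective moduli space \cite{Kol23}. Individual components of such a space can sometimes be found by deforming an example. To determine the whole space one has to classify all stable varieties with the given invariants, with no control in advance on their singularities. The best chance of doing so is at the smallest possible volume.

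For surfaces with $p_g=1$, W.~Liu showed that the smallest volume is $\frac1{143}$ and described the extremal surfaces, also in the presence of a boundary; see \cite[Theorem~3.2]{ALS}. Alexeev, Liu and Sch\"utt \cite{ALS} then identified their moduli stack with $\PP(4,10,\dots,42)$, the base of Brieskorn's family of deformations of $x_0^2+x_1^3+x_2^7$. Alexeev \cite{Ale} extended Brieskorn's family to all dimensions $n$ by means of Sylvester's sequence $2,3,7,43,\dots$. He obtained a weighted projective stack $\cE_n$ of Calabi--Yau varieties with an ample divisor, and showed that it is a connected component of the moduli stack of stable pairs. Threefolds of minimal volume among those with \emph{canonical} singularities and $p_g\ge1$ have volume $\frac1{30}$; they are studied by Bie, Du and Yu \cite{BDY}. With klt singularities, far smaller volumes occur \cite{Tot}.

In this paper we solve both the classification problem and the moduli problem for arbitrary stable threefolds with $p_g\ge1$. No normality or smoothability is assumed.

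\begin{thm}\label{thm:main}
Let $X$ be a stable threefold with $p_g(X)\ge1$. Then
\[
K_X^3\ \ge\ \frac1{42\cdot83\cdot85^2}=\frac1{25186350}.
\]
Equality holds if and only if $X$ is isomorphic to a hypersurface
\[
\bigl(z_0^2+z_1^3+z_2^7+wz_3^{43}+g(w,z_1,z_2,z_3)=0\bigr)\subset\PP(1,1785,1190,510,83),
\]
where the coordinates are $w,z_0,\dots,z_3$, and $g\ne0$ has degree $3570$ and contains no monomial divisible by $z_1^2$, $z_2^6$ or $z_3^{42}$. The moduli stack of these threefolds is isomorphic to the $251$-dimensional weighted projective stack $\cE_3$.
\end{thm}

Thus the moduli stack is smooth, irreducible and rational. By \cite{Ale}, its non-klt locus is a copy of $\cE_2$, which is the moduli stack of surfaces found in \cite{ALS}.

For a pair we put $p_g(X,B)=h^0(K_X+\lfloor B\rfloor)$. The minimal volume then has three regimes.

\begin{thm}\label{thm:pairs}
Let $0<c\le1$. Among the stable threefold pairs $(X,B)$ with $p_g(X,B)\ge1$ whose nonzero coefficients are at least $c$, the minimal volume is
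\[
v(c)=\begin{cases}
\dfrac{c^3}{1806^2}&\text{if } c\le\frac{43}{85},\\[6pt]
\dfrac1{25186350}-\dfrac{42}{83}\Bigl(1-\dfrac{83}{42}c\Bigr)^3&\text{if }\frac{43}{85}<c<\frac{42}{83},\\[6pt]
\dfrac1{25186350}&\text{if } c\ge\frac{42}{83}.
\end{cases}
\]
The pairs of volume $v(c)$ are those of Proposition~\ref{prop:models}. For each $c$, their isomorphism classes correspond bijectively to the points of $\cE_3$.
\end{thm}

For small $c$ this characterizes Alexeev's threefolds numerically.

\begin{cor}\label{cor:CY}
Let $Y$ be a projective threefold with canonical singularities and $K_Y\sim0$, and let $D$ be an effective ample $\QQ$-Cartier Weil divisor. Then $D^3\ge1/1806^2$, with equality exactly for the members of $\cE_3$.
\end{cor}

Most of the proof works in any dimension. Condition $(\mathrm K_n)$ below is stated in Definition~\ref{def:K}. Its main content is that Koll\'ar's conjecturally smallest pair with standard coefficients in dimension $n-1$ is the unique smallest one, by a small explicit margin.

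\begin{thm}\label{thm:all}
For every $n\ge2$, the hypersurfaces $X_\tau$ of Section~\ref{sec:models} form a connected component of the moduli stack of stable $n$-folds, isomorphic to $\cE_n$. If $(\mathrm K_n)$ holds, they are exactly the stable $n$-folds with $p_g\ge1$ of minimal volume.
\end{thm}

We do not classify singularities. A nonzero canonical form on $X$ determines an open subset, the complement of its zeros. The log canonical model of this open set has volume at most $2^nK_X^n$, and this volume is a sum of volumes of boundary components. These are stable pairs of dimension $n-1$ with standard coefficients. For $n=3$ they are pinned down by the following form of Koll\'ar's conjecture for surfaces \cite{Kol94}, which we prove in Section~\ref{sec:surfaces}.

\begin{thm}\label{thm:surface}
Let $(S,\Delta)$ be a normal stable surface pair with standard coefficients and $(K_S+\Delta)^2<1/42^4$. Then $(S,\Delta)$ is $\PP^2$ with four general lines having coefficients $\frac12,\frac23,\frac67,\frac{42}{43}$, and its volume is $1/1806^2$.
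\end{thm}

The first step of its proof adapts an argument that Loginov used for complements \cite[Lemmas~2.4 and~3.1]{Log}: take the cyclic cover defined by a section of least degree, and bound that degree by Hodge theory. Once the boundary is known, the open set is a deformation of the cone over it, as in Pinkham's theory \cite{Pin}. A comparison of discrepancies then recovers $X$ (Section~\ref{sec:minimal}). The stack structure is read off from canonical rings in families, following \cite{ALS,Ale} (Section~\ref{sec:stack}).

\begin{rmk}
We prove $(\mathrm K_n)$ only for $n\le3$. Koll\'ar's conjecture for threefolds, which would be needed for $n=4$, is obtained here only for pairs with a nonzero plurigenus of degree at most $1806$ (Corollary~\ref{cor:Kollar}). For $c<\frac{42}{83}$ we classify the extremal pairs but do not study the scheme structure of their moduli.
\end{rmk}

\noindent\textbf{Notation and Conventions.}
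The ground field is $\CC$. A \emph{stable pair} is a connected projective slc pair $(X,B)$ with $K_X+B$ ample. A \emph{standard coefficient} is a number $1-\frac1m$ with $m\in\ZZ_{>0}\cup\{\infty\}$. The log discrepancy of a prime divisor $E$ over $X$ is written $A_{X,B}(E)$. A \emph{family} of stable varieties is a flat proper morphism with stable fibers such that all the sheaves $\omega^{[m]}$ are flat and commute with base change.

\section{Preliminaries}

\subsection{Canonical forms and log canonical models}

Let $L$ and $L'$ be $\RR$-Cartier divisors on birational normal projective $n$-folds $X$ and $X'$. We write $L\preceq L'$ if $\ord_EL\le\ord_EL'$ for every prime divisor $E$ over $X$. We use two standard facts.
\begin{itemize}
\item[(N)] If $L$ is nef, it suffices to check this inequality for the prime divisors on $X'$. This is the negativity lemma \cite[Lemma~3.39]{KM}.
\item[(V)] If $L\preceq L'$ and both are ample, then $L^n\le L'^n$. If equality holds, the two pullbacks to a common resolution coincide \cite[Theorem~A]{FKL}, so $X\dashrightarrow X'$ is an isomorphism taking $L$ to $L'$.
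\end{itemize}

The \emph{logarithmic order} of a rational $m$-canonical form $\eta$ along $E$ is the integer $\ell_E(\eta)=\ord_E(\eta)+m$. In a finite extension it is multiplied by the ramification index. A canonical form is regular on a smooth projective model if and only if all its logarithmic orders are positive. For a pair $(X,B)$ we have
\begin{equation}\label{eq:order}
\ell_E(\eta)=mA_{X,B}(E)+\ord_E(\dv_X\eta+mB).
\end{equation}

Log canonical pairs of general type have log canonical models in dimension $n\le3$ \cite{KMM}. In higher dimension we include this among our assumptions.

\begin{lem}\label{lem:open}
Let $X$ be a normal projective $n$-fold, $\omega$ a nonzero rational canonical form, $L$ an effective ample $\RR$-Cartier divisor, and $\lambda>0$. Assume the following.
\begin{enumerate}
\item $\ell_E(\omega)\ge\ord_EL$ for every $E$ over $X$.
\item If $E$ is a prime divisor on $X$, then $\ell_E(\omega)\le\lambda\ord_EL$ when $E\subset\Supp L$, and $\ell_E(\omega)\le1$ otherwise.
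\end{enumerate}
Then there is a normal stable pair $(Y,\Sigma)$, birational to $X$ and with $\Sigma=\sum\Sigma_i$ reduced, such that
\[
P:=\dv_Y\omega+\Sigma=\sum\ell_{\Sigma_i}(\omega)\Sigma_i
\qquad\text{and}\qquad L\preceq P\preceq\lambda L.
\]
A finite group acting on $X$ and preserving $L$ and $\CC\omega$ also acts on $(Y,\Sigma)$.
\end{lem}

\begin{proof}
Take an equivariant log resolution $\tilde X\to X$. Let $\tilde\Sigma$ be the reduced divisor made up of all exceptional divisors and the strict transforms of $\Supp L$ and of the poles of $\omega$. Outside $\tilde\Sigma$ the form has neither zeros nor poles, so
\[
\tilde P:=\dv_{\tilde X}\omega+\tilde\Sigma=\sum_{E\subset\tilde\Sigma}\ell_E(\omega)E .
\]
By (1), $\tilde P$ dominates the pullback of $L$, so it is big. Let $(Y,\Sigma)$ be the log canonical model of $(\tilde X,\tilde\Sigma)$. Then $P$ is the pushforward of $\tilde P$, and $L\preceq P$ by (N).

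By (2), the pushforward of $\tilde P$ to $X$ is at most $\lambda L$. Hence every rational function $g\in H^0(Y,mP)=H^0(\tilde X,m\tilde P)$ satisfies $\dv_Xg+m\lambda L\ge0$. Taking $mP$ base point free gives $P\preceq\lambda L$.
\end{proof}

By adjunction, the normalization of $\Sigma_i$ with the different $\Diff(\Sigma-\Sigma_i)$ is a stable pair with standard coefficients \cite[Chapter~4]{Kol13}. Its volume is $P^{n-1}\cdot\Sigma_i$, and
\begin{equation}\label{eq:sum}
P^n=\sum_i\ell_{\Sigma_i}(\omega)\,P^{n-1}\cdot\Sigma_i,\qquad\ell_{\Sigma_i}(\omega)\in\ZZ_{\ge0}.
\end{equation}

\begin{lem}\label{lem:cover}
Let $(X,\Delta)$ be a normal stable pair with standard coefficients. Let $r>0$ be least such that some nonzero rational $r$-canonical form $\eta$ satisfies $N:=\dv\eta+r\Delta\ge0$. Then adjoining $\omega=\eta^{1/r}$ defines an irreducible normal cyclic cover $\pi\colon X'\to X$ of degree $r$. Lemma~\ref{lem:open} applies to $X'$ and $\omega$ with $L=\frac1r\pi^*N$ and $\lambda=r+1$. In particular,
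\begin{equation}\label{eq:cover}
P^n\le r(r+1)^n(K_X+\Delta)^n.
\end{equation}
\end{lem}

\begin{proof}
By minimality, $\eta$ is not a proper power of a pluricanonical form, so the cover is irreducible. Condition (1) follows from \eqref{eq:order}.

Let $E\subset X$ have coefficient $1-1/m_E$ in $\Delta$, and let $E'\subset X'$ lie over $E$ with ramification index $e$. Then
\begin{equation}\label{eq:N}
\ord_EN=\ell_E(\eta)-\frac r{m_E},\qquad
\ell_{E'}(\omega)=e\Bigl(\frac{\ord_EN}r+\frac1{m_E}\Bigr).
\end{equation}
If $\ord_EN>0$, then $\ord_EN\ge1/m_E$, and so $\ell_{E'}(\omega)\le(r+1)\ord_{E'}L$. Suppose $\ord_EN=0$. If $m_E=\infty$, then $\ell_{E'}(\omega)=0$. Otherwise $e$, which is the denominator of $\ell_E(\eta)/r$, equals $m_E$, and $\ell_{E'}(\omega)=1$. This proves (2), and \eqref{eq:cover} follows from (V).
\end{proof}

\subsection{Sylvester hypersurfaces}

Let $s_0=2$ and $s_{i+1}=s_0\cdots s_i+1$. These numbers are pairwise coprime. Fix $n\ge2$ and set
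\[
t=s_n-1=s_0\cdots s_{n-1},\qquad u=t(t+1),\qquad a_i=u/s_i\quad(0\le i\le n).
\]
Then $1+\sum a_i=u$, and hence $a_i\equiv-1\pmod{s_i}$. For $n=3$ we have $t=42$ and $u=1806$.

The \emph{Sylvester pair} of dimension $n-1$ is the hyperplane $(\sum y_i=0)\subset\PP^n$ with boundary $\sum(1-1/s_i)H_i$, where $H_i=(y_i=0)$. Its log canonical class is $H/u$, with $H$ the hyperplane class, so its volume is $u^{1-n}$. Its log canonical ring is
\begin{equation}\label{eq:ring}
\CC[x_0,\dots,x_n]\big/\bigl(\textstyle\sum x_i^{s_i}\bigr),\qquad\deg x_i=a_i .
\end{equation}
Indeed, the degree $m$ part is $H^0(mH-\sum\lceil m/s_i\rceil H_i)$, and $p(y)\mapsto p(x_0^{s_0},\dots,x_n^{s_n})/(x_0\cdots x_n)^m$ identifies it with the degree $m$ part of \eqref{eq:ring}.

For a monomial $\xi^\alpha$ in $\xi_0,\dots,\xi_n$ put $\deg_a\xi^\alpha=\sum a_i\alpha_i$. Let $I$ be the set of exponents $\alpha$ with $0\le\alpha_i\le s_i-2$ and $\delta_\alpha:=u-\deg_a\xi^\alpha>0$. For $\tau\in\A^I$ put
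\[
f_\tau=\sum_{i=0}^n\xi_i^{s_i}+\sum_{\alpha\in I}\tau_\alpha\xi^\alpha,\qquad U_\tau=(f_\tau=0)\subset\A^{n+1}.
\]
Let $Y_\tau$ be the closure of $U_\tau$ in $\PP(1,a_0,\dots,a_n)$, where $\xi_i=x_i/w^{a_i}$, and let $D_\tau=Y_\tau\cap(w=0)$. Finally, let
\[
\cE_n=\bigl[(\A^I\setminus0)/\Gm\bigr],\quad\text{with weights }\delta_\alpha .
\]

\begin{thm}[Alexeev {\cite[Section~1]{Ale}}]\label{thm:Alexeev}
For $\tau\ne0$, the variety $Y_\tau$ is normal, $K_{Y_\tau}\sim0$, and $(Y_\tau,D_\tau)$ is log canonical. The variety $U_0$ is not log canonical. One has $\dim\cE_2=10$ and $\dim\cE_3=251$.
\end{thm}

The structure at infinity is elementary. At a nonzero point of the affine cone over $Y_\tau$ with $w=0$, the cone is smooth, and $w$ and the $x_i$ vanishing at that point are part of a system of coordinates. The action of $\Gm$ on the cone is free in codimension one. It follows that
\begin{equation}\label{eq:infinity}
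\text{near $D_\tau$, the pair $(Y_\tau,D_\tau)$ is plt and $\bigl(Y_\tau,D_\tau+\textstyle\sum(x_i=0)\bigr)$ is lc.}
\end{equation}

We also need the normal form of \cite{Ale} as a statement about a group action. Let $V$ be the variety of polynomials in $\xi$ with $\deg_a\le u$ in which every $\xi_i^{s_i}$ has nonzero coefficient. Let $G'$ be the group of substitutions $\xi_i\mapsto\lambda_i\xi_i+p_i(\xi)$ with $\lambda_i\ne0$ and $\deg_ap_i<a_i$. The group $G=G'\times\Gm$ acts on $V$ by substituting and rescaling. By coprimality, the only monomials of degree $u$ are the $\xi_i^{s_i}$, and the only monomial of degree $a_i$ is $\xi_i$.

\begin{lem}\label{lem:normal}
The map $\tau\mapsto f_\tau$ induces an isomorphism $[\A^I/\Gm]\cong[V/G]$, where $\lambda\in\Gm$ acts by $f\mapsto\lambda^uf(\lambda^{-a_0}\xi_0,\dots,\lambda^{-a_n}\xi_n)$.
\end{lem}

\begin{proof}
The group $G$ acts transitively on the tuples of coefficients of the $\xi_i^{s_i}$. By coprimality the stabilizer of $(1,\dots,1)$ is $G_1\rtimes\Gm$, where $G_1\subset G'$ is defined by $\lambda_i=1$. Let $V_1\subset V$ be the corresponding fiber. It suffices to show that the action map $G_1\times\A^I\to V_1$ is an isomorphism.

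This is a $\Gm$-equivariant map of affine spaces with positive weights, so it is enough to check its differential at the origin:
\[
(p_0,\dots,p_n,\tau)\longmapsto\sum s_i\xi_i^{s_i-1}p_i+\sum\tau_\alpha\xi^\alpha .
\]
This is bijective, because a monomial of degree less than $u$ whose exponent is not in $I$ is divisible by exactly one $\xi_i^{s_i-1}$.
\end{proof}

\begin{prop}\label{prop:recognize}
Let $(Y,D)$ be a normal stable pair of dimension $n$, with $D$ a prime divisor and $K_Y\sim0$. Suppose that the normalization of $D$ with its different is the Sylvester pair. Then $(Y,D)\cong(Y_\tau,D_\tau)$ for some $\tau\ne0$. Every isomorphism $(Y_\tau,D_\tau)\cong(Y_{\tau'},D_{\tau'})$ comes from the action of $\Gm$.
\end{prop}

\begin{proof}
By inversion of adjunction, $(Y,D)$ is plt near $D$ and $D$ is normal. Since $D$ is $\QQ$-Cartier, $Y$ is klt near $D$ and the sheaves $\cO_Y(mD)$ are Cohen--Macaulay there \cite[Corollary~5.25]{KM}. Hence $\cO_Y(mD)/\cO_Y((m-1)D)$ is a reflexive sheaf on $D$. It can therefore be computed at the codimension one points of $D$, where $Y$ has cyclic quotient singularities. As $D\sim K_Y+D$, the residue map gives
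\[
0\to\cO_Y((m-1)D)\to\cO_Y(mD)\to\cO_D(\lfloor m(K_D+\Diff)\rfloor)\to0 .
\]
For $m\ge2$ we have $H^1(\cO_Y((m-1)D))=0$ by \cite[Theorem~1.7]{Fuj}. For $m=1$ the last sheaf has no sections.

Let $R=\bigoplus H^0(Y,mD)$ and let $w\in R_1$ define $D$. We have shown that $R/(w)$ is the ring \eqref{eq:ring}. As $w$ is not a zero divisor, $R=\CC[w,x_0,\dots,x_n]/(F)$ with $F\equiv\sum x_i^{s_i}\pmod w$. By Lemma~\ref{lem:normal} we may take $F|_{w=1}=f_\tau$, and $\tau\ne0$ because $Y$ is log canonical.

The functions on $U_\tau$ with a pole of order at most $m$ along $D_\tau$ are the restrictions of polynomials with $\deg_a\le m$. An isomorphism of pairs preserves this filtration, so it is given by an element of $G$. The last assertion now follows from Lemma~\ref{lem:normal}.
\end{proof}

\section{Stable surface pairs with standard coefficients and small volume}\label{sec:surfaces}

We recall the classical facts about normal stable curve pairs with standard coefficients. If the degree is less than $\frac16$, the pair is $\PP^1$ with three points of finite orders $(m_1,m_2,m_3)$, and $m_1+m_2+m_3\ge10$. The two smallest degrees are $\frac1{42}$ for $(2,3,7)$ and $\frac1{24}$ for $(2,3,8)$. All other degrees are at least $\frac1{20}$.

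\begin{proof}[Proof of Theorem~\ref{thm:surface}]
A normal stable surface pair with standard coefficients that is not klt has volume at least $1/(7\cdot42)^2$ by \cite[Theorem~5.8]{AL}. So $(S,\Delta)$ is klt.

Take $r,\eta,N$, the cover $\pi\colon S'\to S$ and the form $\omega$ as in Lemma~\ref{lem:cover}, and let $(Y,\Sigma)$ and $P$ be given by Lemma~\ref{lem:open}. By \eqref{eq:order}, all logarithmic orders of $\omega$ are positive. Hence $S'$ has a smooth minimal model $W$ with $p_g(W)\ge1$. The Galois group $\mu_r$ acts on $W$, and it acts on $\omega$ by a faithful character $\chi$.

\smallskip
\emph{Step 1: $r\le66$.}
A nonzero eigenvector in $H^0(W,K_W)$ can be written as $\theta\,\omega^{1-j}$, where $1\le j\le r$ and $\theta$ is a rational $j$-canonical form on $S$. For each curve $E\subset S$, regularity gives
\[
\ell_E(\theta)>(j-1)\frac{\ell_E(\eta)}r\ge\frac{j-1}{m_E}.
\]
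Since $m_E\ell_E(\theta)$ is an integer, it is at least $j$. This says that $\dv\theta+j\Delta\ge0$, so $j=r$ by minimality. Thus $\mu_r$ acts on all of $H^0(W,K_W)$ by $\chi$.

Suppose $r>1$. The $\varphi(r)$ Galois conjugates of $\chi$ have equal multiplicities in $H^2(W,\CC)$, and there is an invariant ample class. Noether's formula gives
\[
\varphi(r)\,p_g(W)\le b_2(W)-1=9+12p_g(W)-8q(W)-K_W^2\le21\,p_g(W).
\]
So $\varphi(r)\le21$, which implies $r\le66$.

\smallskip
\emph{Step 2: $r=42$.}
By \eqref{eq:cover} we have $P^2<66\cdot67^2/42^4<\frac2{21}$. By \eqref{eq:sum}, every component of $\Sigma$ has $P$-degree less than $\frac16$. So its different has no coefficient $1$, and it meets no other component. Since $\Sigma$ supports an ample divisor, it is connected, and hence irreducible. By inversion of adjunction, $\Sigma$ is a smooth rational curve through exactly three singular points of $Y$, which are cyclic quotient singularities of orders $m_1,m_2,m_3$.

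Write $P=k\Sigma$ and $m=\operatorname{lcm}(m_1,m_2,m_3)$. If $k\ge2$, then $P\cdot\Sigma<\frac1{21}$. The orders are then $(2,3,7)$ or $(2,3,8)$, and in both cases $P\cdot\Sigma=1/m$. This gives $\Sigma^2=1/(km)$, which is impossible because $m\Sigma$ is Cartier. So $k=1$, that is, $\dv_Y\omega=0$.

As $\omega$ is regular on $W$, the surface $Y$ has canonical singularities and $W$ is its minimal resolution. The three points have types $A_{m_i-1}$, so
\[
\rho(W)\ge m_1+m_2+m_3-2\ge8 .
\]
The transcendental lattice of $W$ therefore has rank at most $14$. The character $\chi$ occurs in it, so $\varphi(r)\le14$ and $r\le42$.

Now \eqref{eq:cover} gives $P^2<43^2/42^3<\frac1{24}$. So the orders are $(2,3,7)$ and $P^2=\frac1{42}$. Using \eqref{eq:cover} once more, $r(r+1)^2>42^3$. Hence $r=42$.

\smallskip
\emph{Step 3: the plane model.}
By Proposition~\ref{prop:recognize}, $(Y,\Sigma)=(Y_\tau,D_\tau)$ with $n=2$, and $\tau$ is fixed by $\mu_{42}\subset\Gm$. All weights $\delta_\alpha$ are at most $42$, so after rescaling $f_\tau=\xi_0^2+\xi_1^3+\xi_2^7+1$. The quotient $Y/\mu_{42}$ is birational to $S$. It is the plane $(y_0+y_1+y_2+y_3=0)\subset\PP^3$, with $y_i/y_3=\xi_i^{s_i}$, and the quotient map is ramified to orders $2,3,7,42$ over the lines $H_0,\dots,H_3$.

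Put $\Gamma=\frac12H_0+\frac23H_1+\frac67H_2+H_3$. Then $\dv_{\PP^2}\eta+42\Gamma=H_3$, so
\begin{equation}\label{eq:plane}
\ell_E(\eta)=42A_{\PP^2,\Gamma}(E)+\ord_EH_3
\end{equation}
for all $E$. If $E\ne H_3$ has its center in $H_3$, then $A_{\PP^2,\Gamma}(E)\ge\frac17$.

The inequalities of Lemma~\ref{lem:open} descend to $N\preceq H_3\preceq43N$. Put $\nu=\ord_{H_3}N$. Then $N\preceq\nu H_3$ by (N). Intersecting on a common resolution, we get
\[
\nu=N\cdot H_3\le43N^2<\frac{43}{42^2}<\frac1{41}.
\]

\smallskip
\emph{Step 4: conclusion.}
Suppose that every component $E$ of $N$ has $\ord_EN\ge2/m_E$. By \eqref{eq:N} we could then take $\lambda=22$ in Lemma~\ref{lem:cover}. This gives $\frac1{42}\le42\cdot22^2(K_S+\Delta)^2$, contrary to the hypothesis. So some component $E$ has $\ord_EN=1/m_E$, that is, $m_E\ell_E(\eta)=43$. Its center on $\PP^2$ lies in $H_3$.

If $m_E=1$, then $\ell_E(\eta)=43$ and $\ord_EH_3\ge1/\nu>41$. By \eqref{eq:plane} this gives $43\ge6+42$, which is absurd. So $m_E=43$ and $\ell_E(\eta)=1$, and \eqref{eq:plane} forces $E=H_3$. Then $\nu=\frac1{43}$, so $43N\preceq H_3\preceq43N$. Therefore $S=\PP^2$, and
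\[
\Delta=\tfrac1{42}(N-\dv\eta)=\Gamma-\tfrac1{43}H_3 .\qedhere
\]
\end{proof}

\begin{cor}\label{cor:Kollar}
Let $(X,\Delta)$ be a normal stable threefold pair with standard coefficients, and suppose that $h^0(\lfloor m(K_X+\Delta)\rfloor)>0$ for some $m>0$. Then
\[
(K_X+\Delta)^3\ge\frac1{1806^2\,m(m+1)^3}.
\]
In particular, Koll\'ar's conjectural bound $(1806\cdot1807)^{-3}$ holds if $m\le1806$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:cover}. By \eqref{eq:sum} and Theorem~\ref{thm:surface} we have $P^3\ge1/1806^2$. Now use \eqref{eq:cover} and $r\le m$.
\end{proof}

\section{Three compactifications of $U_\tau$}\label{sec:models}

We return to arbitrary $n\ge2$ and introduce a second system of weights:
\begin{gather*}
d=t(2t+1),\qquad b_i=d/s_i\quad(i<n),\qquad b_n=2t-1,\\
c_-=\frac{t+1}{2t+1},\qquad c_+=\frac t{2t-1}.
\end{gather*}
One checks directly that
\[
a_i=c_-b_i\ \ (i<n),\qquad a_n=c_+b_n,\qquad2+\sum b_i=d,\qquad c_+-c_-=c_+/d .
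\]
Put $v=d/\prod b_i=c_+d^{1-n}$ and
\begin{equation}\label{eq:vc}
v(c)=\begin{cases}
c^nu^{1-n}&\text{if }0<c\le c_-,\\
v-c_+(1-c/c_+)^n&\text{if }c_-<c<c_+,\\
v&\text{if }c_+\le c\le1 .
\end{cases}
\end{equation}
For $n=2$ this is Liu's function \cite[Theorem~3.2]{ALS}. For $n=3$ it is the function of Theorem~\ref{thm:pairs}. We write $\deg_b\xi^\alpha=\sum b_i\alpha_i$.

\begin{lem}\label{lem:weights}
A monomial has $\deg_a\le u$ if and only if it has $\deg_b\le d$. It has $\deg_a\le a_i$ if and only if it has $\deg_b\le b_i$. Among the monomials with $\deg_b\le d$, the difference $d-\deg_b$ is $0$ for $\xi_i^{s_i}$ with $i<n$, is $1$ for $\xi_n^{s_n}$, and is at least $2$ for all the others.
\end{lem}

\begin{proof}
Let $e=\sum_{i<n}\alpha_it/s_i\in\ZZ$. Then
\[
\deg_a\xi^\alpha=(t+1)e+t\alpha_n,\qquad\deg_b\xi^\alpha=(2t+1)e+(2t-1)\alpha_n .
\]
Fix an integer $e_0\le t$ and put $j=e_0-e$. The conditions $\deg_a\le(t+1)e_0$ and $\deg_b\le(2t+1)e_0$ read
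\[
\alpha_n\le j+\frac jt\qquad\text{and}\qquad\alpha_n\le j+\frac{2j}{2t-1}.
\]
Each holds exactly when $\alpha_n\le j$ or $(j,\alpha_n)=(t,t+1)$. Taking $e_0=t$ and $e_0=t/s_i$ gives the first assertion, and the second for $i<n$. For $i=n$, both conditions allow only $1$ and $\xi_n$.

Now let $e_0=t$. If $\alpha_n\le j$, then $d-\deg_b\ge2j$, and $j=0$ occurs only for $\xi_i^{s_i}$ with $i<n$. The remaining monomial is $\xi_n^{s_n}$, of degree $(t+1)(2t-1)=d-1$.
\end{proof}

For $\tau\ne0$, let $X_\tau$ be the closure of $U_\tau$ in $\PP(1,b_0,\dots,b_n)$, where $\xi_i=z_i/w^{b_i}$. By Lemma~\ref{lem:weights} its equation has degree $d$ and is of the form
\begin{equation}\label{eq:X}
z_0^{s_0}+\dots+z_{n-1}^{s_{n-1}}+wz_n^{s_n}+w^2(\cdots)=0 .
\end{equation}
Let $T_\tau=X_\tau\cap(w=0)$, and let $\omega_\tau$ be a generator of the canonical sheaf of $Y_\tau$.

\begin{lem}\label{lem:X}
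The variety $X_\tau$ is normal and stable, with $p_g=1$ and volume $v$. Its canonical ring is the hypersurface ring of \eqref{eq:X}, and $\dv_{X_\tau}\omega_\tau$ is the prime divisor $T_\tau$.
\end{lem}

\begin{proof}
Along $w=0$ the partial derivatives of \eqref{eq:X} include $s_iz_i^{s_i-1}$ for $i<n$, and $z_n^{s_n}$. So the affine cone is smooth there, away from the origin. Where $w\ne0$ the cone is $U_\tau\times\Gm$. By Theorem~\ref{thm:Alexeev} the cone is therefore normal, and $X_\tau$ is log canonical, with only quotient singularities along $T_\tau$.

The polynomial $\sum_{i<n}z_i^{s_i}$ is irreducible and $\gcd(b_0,\dots,b_n)=1$. So $T_\tau$ is prime, and $\Gm$ acts freely on the cone in codimension one. Adjunction gives $K_{X_\tau}=\cO(d-1-\sum b_i)=\cO(1)$, from which the canonical ring, $p_g$ and the volume follow. Finally, $\dv\omega_\tau$ is a multiple of $T_\tau$ linearly equivalent to $T_\tau$, so it equals $T_\tau$.
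\end{proof}

For every prime divisor $E$ over $Y_\tau$ we have
\begin{equation}\label{eq:ord}
\ord_ED_\tau=\max_i\Bigl\{0,\frac{-\ord_E\xi_i}{a_i}\Bigr\},\qquad
\ord_ET_\tau=\max_i\Bigl\{0,\frac{-\ord_E\xi_i}{b_i}\Bigr\}.
\end{equation}
Let $Z_\tau$ be the normalized graph of $X_\tau\dashrightarrow Y_\tau$, and let $\tilde D,\tilde T\subset Z_\tau$ be the strict transforms of $D_\tau$ and $T_\tau$.

\begin{prop}\label{prop:models}
For $\tau\ne0$, consider the pair
\[
(Y_\tau,cD_\tau)\ \text{ if }c\le c_-,\qquad(Z_\tau,c\tilde D)\ \text{ if }c_-<c<c_+,\qquad(X_\tau,0)\ \text{ if }c\ge c_+ .
\]
Let $L_c$ be the sum of $\dv\omega_\tau$ and the boundary. Then the following holds.
\begin{enumerate}
\item The pair is stable, with $p_g=1$ and volume $v(c)$.
\item $L_c\preceq cD_\tau$ and $L_c\preceq T_\tau$.
\item Two parameters give isomorphic pairs if and only if they define the same point of $\cE_n$.
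\end{enumerate}
\end{prop}

\begin{proof}
With $\rho^{t+1}=w$, the map $X_\tau\dashrightarrow Y_\tau$ is
\[
(w:z_0:\dots:z_n)\longmapsto(\rho^{2t+1}:z_0:\dots:z_{n-1}:\rho z_n).
\]
As $X_\tau$ is normal, this is a morphism away from $p=(0:\dots:0:1)$. The fiber of $Z_\tau$ over $p$ maps finitely into $D_\tau$. Hence $\tilde D$ and $\tilde T$ are the only divisors of $Z_\tau$ outside $U_\tau$. They are distinct, since $\omega_\tau$ has logarithmic orders $1$ and $2$ along them. In particular $\tilde D$ lies over $p$, and $\dv_{Z_\tau}\omega_\tau=\tilde T$.

By \eqref{eq:ord}, the pullbacks of $c_-D_\tau$ and $T_\tau$ to $Z_\tau$ are $c_-\tilde D+\tilde T$ and $c_+\tilde D+\tilde T$. So in all three cases $L_c$ pulls back to
\[
\min(c,c_+)\,\tilde D+\min(c/c_-,1)\,\tilde T,
\]
which proves (2).

In the two outer ranges, (1) follows from Theorem~\ref{thm:Alexeev} and Lemma~\ref{lem:X}. Let $c_-<c<c_+$. Then $L_c$ is a positive combination of the pullbacks of $D_\tau$ and $T_\tau$, so it is ample. The pair $(Z_\tau,c_+\tilde D)$ is crepant to $X_\tau$, and $\tilde D$ is $\QQ$-Cartier, so $(Z_\tau,c\tilde D)$ is log canonical. Also $1\le p_g(Z_\tau)\le p_g(X_\tau)=1$.

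On $\tilde D$ the class $c_+\tilde D+\tilde T$ is trivial, and $c_-\tilde D+\tilde T$ is the pullback of $c_-H/u=H/d$. So $L_c|_{\tilde D}$ is the pullback of $(1-c/c_+)H$. The derivative of $L_c^n$ with respect to $c$ is therefore $n(1-c/c_+)^{n-1}$. Integrating from $c_+$ gives $L_c^n=v(c)$.

For (3), the first range is covered by Proposition~\ref{prop:recognize}. In the middle range, an isomorphism preserves $\tilde D$ and the unique effective canonical divisor $\tilde T$, so it descends to the pairs $(Y_\tau,D_\tau)$. In the last range, it preserves $T_\tau$, and hence the filtration by $\deg_b$. By Lemma~\ref{lem:weights} it is given by an element of $G$, and Lemma~\ref{lem:normal} applies.
\end{proof}

The next lemma is the reason for the choice of the weights $b_i$.

\begin{lem}\label{lem:key}
If $E$ is a prime divisor over $Y_\tau$ with $\ell:=\ell_E(\omega_\tau)\ge2$, then $\ord_ET_\tau\le\ell-1$.
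\end{lem}

\begin{proof}
Put $\theta=\ord_ED_\tau$, and let $\theta_i=\ord_E\xi_i+a_i\theta\ge0$ be the order of the divisor $(x_i=0)$. By \eqref{eq:order}, $\ell-\theta=A_{Y_\tau,D_\tau}(E)\ge0$. By \eqref{eq:ord},
\[
\ord_ET_\tau=\max_i\Bigl\{0,\frac{a_i\theta-\theta_i}{b_i}\Bigr\}\le c_+\theta .
\]
Since $c_+<\frac23$, this settles the case $\ell\ge3$. It also settles the case $\ell=2$ when $\theta\le1/c_+=2-\frac1t$.

So let $\ell=2$ and $\theta>2-\frac1t$. The center of $E$ lies in $D_\tau$, and \eqref{eq:infinity} gives
\[
\sum\theta_i\le2-\theta<\frac1t .
\]
The $x_i$ have no common zero on $D_\tau$, so $\theta_j=0$ for some $j$. Hence $u\theta\in\ZZ$, and $\theta_i\in\frac1{s_i}\ZZ$ for all $i$. It follows that $\theta_i=0$ for $i<n$.

If also $\theta_n=0$, then every $a_i\theta$ is an integer, so $\theta=2$ and $A_{Y_\tau,D_\tau}(E)=0$. As the pair is plt near $D_\tau$, this means $E=D_\tau$, contradicting $\ell=2$. So $\theta_n\ge\frac1{t+1}$, and $\theta\le2-\theta_n\le1/c_-$. Therefore $a_i\theta\le b_i$ for $i<n$, and
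\[
a_n\theta-\theta_n\le2t-(t+1)\theta_n\le b_n .\qedhere
\]
\end{proof}

\section{Stable pairs with $p_g\ge1$ of minimal volume}\label{sec:minimal}

We have $2^nv/u^{1-n}=\bigl(1+\frac1{2t-1}\bigr)\bigl(1+\frac1{2t+1}\bigr)^{n-1}$. Since $t\ge3n$, it follows that
\begin{equation}\label{eq:margin}
u^{1-n}<2^nv<2u^{1-n}.
\end{equation}

\begin{defn}\label{def:K}
Condition $(\mathrm K_n)$ consists of the following two statements.
\begin{enumerate}
\item Projective log canonical pairs of general type of dimension $n$ have log canonical models.
\item The Sylvester pair is the only normal stable pair of dimension $n-1$ with standard coefficients and volume at most $2^nv$.
\end{enumerate}
\end{defn}

Condition $(\mathrm K_2)$ holds because $\frac4{143}<\frac1{24}$. Condition $(\mathrm K_3)$ holds by Theorem~\ref{thm:surface}, because $25186350>8\cdot42^4=24893568$.

\begin{thm}\label{thm:minimal}
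Assume $(\mathrm K_n)$. Let $(X,B)$ be a stable pair of dimension $n$ with $p_g(X,B)\ge1$, whose nonzero coefficients are at least $c$. Then $(K_X+B)^n\ge v(c)$. Equality holds exactly for the pairs of Proposition~\ref{prop:models}.
\end{thm}

\begin{proof}
First let $X$ be normal, and suppose that $(K_X+B)^n\le v(c)$. We must show that $(X,B)$ is one of the listed pairs. Choose $0\ne\omega\in H^0(K_X+\lfloor B\rfloor)$, and put $L=\dv\omega+B\ge0$ and $\ell_E=\ell_E(\omega)$. If a prime divisor $E\subset X$ has coefficient $\beta_E$ in $B$, then
\begin{equation}\label{eq:L}
\ord_EL=\ell_E-1+\beta_E .
\end{equation}
For $E\subset\Supp L$ there are two possibilities. Either $\ell_E=1$ and $\ord_EL\ge c$, or $\ell_E\ge2$ and $\ord_EL\ge\ell_E/2$. Together with \eqref{eq:order}, this shows that Lemma~\ref{lem:open} applies with $\lambda=\max(2,1/c)$. By \eqref{eq:vc} and \eqref{eq:margin}, the resulting pair $(Y,\Sigma)$ satisfies
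\[
P^n\le\lambda^nv(c)\le2^nv .
\]

By \eqref{eq:sum} and $(\mathrm K_n)$, every component of $P$ gives the Sylvester pair, of volume $u^{1-n}$. By \eqref{eq:margin}, $P$ is then a single prime divisor $D$, with coefficient one. By inversion of adjunction $(Y,\Sigma)$ is plt near $D$, so no other component of $\Sigma$ meets $D$. But $D$ is ample, so $\Sigma=D$ and $\dv_Y\omega=0$. By Proposition~\ref{prop:recognize} we may assume that $(Y,D)=(Y_\tau,D_\tau)$ and $\omega=\omega_\tau$.

We claim that $L_c\preceq L$. By (N) and Proposition~\ref{prop:models}(2), it suffices to prove that
\[
\ord_EL\ge\min(c\ord_ED_\tau,\ \ord_ET_\tau)
\]
for every prime divisor $E$ on $X$. If $E\not\subset\Supp L$, then $\ord_ED_\tau=0$, because $D_\tau=P\preceq\lambda L$. If $E\subset\Supp L$ and $\ell_E=1$, then $\ord_ED_\tau\le1$ because $(Y_\tau,D_\tau)$ is log canonical, while $\ord_EL\ge c$. If $\ell_E\ge2$, then $\ord_EL\ge\ell_E-1\ge\ord_ET_\tau$ by \eqref{eq:L} and Lemma~\ref{lem:key}. This proves the claim.

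Since $L^n\le v(c)=L_c^n$, fact (V) identifies $X$ with the variety of Proposition~\ref{prop:models}, and $L$ with $L_c$. The boundaries agree too, as $B=L-\dv\omega$.

Now let $X$ be non-normal. Since $X$ is connected, every component of its normalization carries a nonzero conductor, which appears in the boundary with coefficient one. A nonzero section of $K_X+\lfloor B\rfloor$ shows that $p_g\ge1$ for one of these normal stable pairs. No pair of Proposition~\ref{prop:models} has a coefficient equal to one. So the volume of this component, and hence that of $(X,B)$, is greater than $v(c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs} and Corollary~\ref{cor:CY}]
Theorem~\ref{thm:pairs} is the case $n=3$ of Theorem~\ref{thm:minimal} and Proposition~\ref{prop:models}. For the corollary, apply it to the stable pair $(Y,cD)$ with $0<c\ll1$.
\end{proof}

\section{The moduli stack}\label{sec:stack}

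\begin{thm}\label{thm:stack}
For every $n\ge2$, the varieties $X_\tau$ define an isomorphism from $\cE_n$ onto an open and closed substack of the moduli stack of stable $n$-folds.
\end{thm}

\begin{proof}
Let $V^\circ\subset V$ be the complement of the orbit of $f_0$. By Lemma~\ref{lem:normal} it is open, and $[V^\circ/G]=\cE_n$.

Let $A$ be a $\CC$-algebra of finite type and $f\in V^\circ(A)$. By Lemma~\ref{lem:weights} we can homogenize $f$ to a polynomial $F\in A[w,z_0,\dots,z_n]$ of degree $d$. Put $\cX_f=\operatorname{Proj}A[w,z]/(F)$. The sheaves $\cO_{\cX_f}(m)$ are flat over $A$ with reflexive fibers. They agree with $\omega^{\otimes m}$ outside a subset of codimension at least two in each fiber. So $\cX_f$ is a family of stable varieties, with relative canonical ring $A[w,z]/(F)$.

An isomorphism $\cX_f\cong\cX_{f'}$ induces a graded isomorphism of these rings, which multiplies $w$ by a unit. Rescaling by the grading does not change the map on $\operatorname{Proj}$, so we may arrange that $w$ is fixed. Since $b_i<d$, the isomorphism lifts uniquely to a graded automorphism of $A[w,z]$, and this takes one equation to a unit multiple of the other. By Lemma~\ref{lem:weights}, the graded automorphisms fixing $w$ form the group $G'(A)$. Different elements of this group induce different maps on $(w\ne0)$. So the isomorphisms $\cX_f\cong\cX_{f'}$ correspond bijectively to the elements of $G(A)$ carrying $f$ to $f'$. Thus $[V^\circ/G]$ is a full substack of the moduli stack.

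To see that it is open, let $\pi\colon\cX\to\operatorname{Spec}A$ be any family of stable varieties with $\cX_s\cong X_\tau$ at a closed point $s$. The canonical ring of $X_\tau$ has depth $n+1\ge3$, so $H^1(X_\tau,\omega^{[m]})=0$ for all $m$. For $m\ge2$ this group vanishes on every fiber \cite[Theorem~1.7]{Fuj}. After shrinking around $s$, the same holds for $m=0,1$. Hence the finitely generated algebra
\[
R=\bigoplus_{m\ge0}\pi_*\omega^{[m]}
\]
is flat over $A$, and its formation commutes with base change.

Lift the generators $w,z_0,\dots,z_n$ from the fiber over $s$. After shrinking again, they generate $R$. By flatness and Nakayama's lemma, we may also assume that the relations are generated by a single lift $F$ of \eqref{eq:X}, in which the coefficients of $z_0^{s_0},\dots,z_{n-1}^{s_{n-1}}$ and $wz_n^{s_n}$ are units. By Lemma~\ref{lem:weights}, $f=F|_{w=1}$ lies in $V(A)$. It lies in $V^\circ(A)$ because the fibers are stable. So $\cX\cong\cX_f$ near $s$.

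The substack is therefore open. It is also closed, because $\cE_n$ is proper and the moduli stack is separated.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:all}]
Theorem~\ref{thm:all} follows from Theorem~\ref{thm:stack} and the case $c=1$ of Theorem~\ref{thm:minimal}. For $n=3$, condition $(\mathrm K_3)$ holds, $d=3570$, $(b_0,b_1,b_2,b_3)=(1785,1190,510,83)$, and
\[
v=\frac{42}{83\cdot3570^2}=\frac1{25186350}.
\]
By Lemma~\ref{lem:weights}, the equations in Theorem~\ref{thm:main} are exactly those of the $X_\tau$ with $\tau\ne0$.
\end{proof}

\end{document}
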